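\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\setenumerate[1]{leftmargin=*,label=(\roman*)}
\newtheorem{bigthm}{Theorem}
\renewcommand{\thebigthm}{\Alph{bigthm}}
\newtheorem{bigcor}[bigthm]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathcal{R}^+}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\cp}[1]{\mathbb{CP}^{#1}}
\newcommand{\rp}[1]{\mathbb{RP}^{#1}}
\newcommand{\KO}{\mathrm{KO}}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\T}{\mathbf{T}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\tor}{\mathrm{tor}}
\newcommand{\cyl}{\mathrm{cyl}}
\newcommand{\op}{\mathrm{op}}
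\newcommand{\ahat}{\hat{\mathcal{A}}}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\inn}{int}
\DeclareMathOperator{\trf}{trf}
\DeclareMathOperator{\inddiff}{inddiff}

\begin{document}
\title[The index difference and totally nonspin manifolds]{Surjectivity of the index difference on totally nonspin manifolds with spin boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a totally nonspin manifold of dimension at least $7$ with spin boundary, we show that the index difference of the boundary maps every homotopy group of the space of positive scalar curvature metrics onto the corresponding real $K$-group. We also show that from dimension $6$ on, every value of the index difference is attained by a family of metrics on the disc which becomes nullhomotopic in every totally nonspin manifold. In particular, the index difference of a spin manifold of dimension at least $6$ is integrally surjective in all degrees.
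\end{abstract}
\maketitle

\section{Introduction}
\noindent Let $M$ be a compact manifold. We write $\R(M)$ for the space of metrics of positive scalar curvature (psc-metrics) on $M$ which are cylindrical near $\partial M$. Most of what is known about its higher homotopy groups comes from the Dirac operator. This operator is unavailable if $M$ is \emph{totally nonspin}, that is, if the universal cover of $M$ is not spin.

Frenck \cite{Fre23} discovered that if such an $M$ has spin boundary, then the Dirac operator of the boundary detects elements of $\pi_0(\R(M))$ and sometimes of $\pi_1(\R(M))$. In this article we extend his results to all homotopy groups and remove the auxiliary hypotheses.

\subsection{Metrics on manifolds with boundary}
Let $\res\colon\R(M)\to\R(\partial M)$ be the restriction map, put $\R(M)_h=\res^{-1}(h)$, and abbreviate $\KO_j=\KO^{-j}(\mathrm{pt})$. For a spin manifold $N^n$ and $g\in\R(N)_h$, Hitchin's index difference is a map
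\[\inddiff_g\colon\pi_k(\R(N)_h,g)\to\KO_{n+k+1}.\]

\begin{bigthm}\label{A}
Let $M$ be a compact, connected, totally nonspin manifold of dimension $d\ge7$ with non-empty spin boundary. For every $g\in\R(M)$, with $h=\res(g)$, and every $k\ge0$, the composition
\[\pi_k(\R(M),g)\xrightarrow{\ \res\ }\pi_k(\R(\partial M),h)\xrightarrow{\ \inddiff_h\ }\KO_{d+k}\]
is surjective.
\end{bigthm}

\begin{rem}
\begin{enumerate}
\item For example, $\pi_{4j}(\R(\cp{2n}\setminus\inn D^{4n}))$ has a summand $\Z$ for all $n\ge2$ and $j\ge1$, at every base point.
\item If the spin structure of $\partial M$ extends over $M$, the composition is zero. Theorem \ref{A} also fails for $d=4$, since $\R(S^3)$ is connected \cite{Mar12}. We do not settle the cases $d=5,6$.
\item By \cite[Theorem A]{FK26}, the result carries over to the space of psc-metrics with minimal, Yamabe positive boundary.
\end{enumerate}
\end{rem}

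\begin{rem}[State of the art]
For oriented $M$ with $d\ge8$, the case $k=0$ is \cite[Theorem A]{Fre23}. That theorem also treats $k=1$ for $d\equiv0,1\ (8)$ and a particular metric $h$, provided that $\partial M$ is nullbordant over $B\Spin\times B\pi_1(\partial M)$. We know of no earlier result of this kind for $k\ge2$.
\end{rem}

\subsection{Families of psc-metrics on discs}
A family of metrics on the disc with non-zero index difference remains non-trivial in every spin manifold. The totally nonspin case behaves differently in all degrees.

\begin{bigthm}\label{B}
Let $d\ge6$, $k\ge0$, $g_0\in\R(D^d)_h$ and $\xi\in\KO_{d+k+1}$. There is a class $u\in\pi_k(\R(D^d)_h,g_0)$ with $\inddiff_{g_0}(u)=\xi$ and the following property. For every closed, connected, totally nonspin manifold $M^d\supset D^d$ and every $g\in\R(M\setminus\inn D^d)_h$, the class $u\cup g\in\pi_k(\R(M),g_0\cup g)$ is trivial.
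\end{bigthm}

\noindent The case $k=0$, $d\equiv0,1\ (8)$, with $M$ oriented, is \cite[Theorem B]{Fre23}. For $d\equiv3\ (4)$ we get infinitely many pairwise non-concordant metrics on $D^d$ which all become isotopic in $M$. Question 4.1 of \cite{Fre23} asks for this behaviour of a particular sequence of metrics; we obtain it for a sequence with the same index differences.

The construction also gives a result about spin manifolds.

\begin{bigcor}\label{C}
Let $N$ be a compact spin manifold of dimension $n\ge6$ and let $g\in\R(N)_h$. Then $\inddiff_g\colon\pi_k(\R(N)_h,g)\to\KO_{n+k+1}$ is surjective for all $k\ge0$.
\end{bigcor}

\begin{rem}
Botvinnik, Ebert and Randal-Williams \cite[Theorems A, D, E]{BERW} proved that this map is non-zero whenever its target is, and that it is onto for $k<n$ if $n$ is even. Away from the prime $2$ they bounded the index of the image in terms of Bernoulli numbers, and a computer calculation showed the bound to be $1$ in a large finite range. The preprint \cite{Per17} extends the non-triviality to $n=5$. To our knowledge, integral surjectivity in all degrees was known only after stabilising by products with a Bott manifold.
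\end{rem}

Like \cite{Fre23}, we exploit the difference between spin and oriented bordism. The new ingredient is Theorem \ref{thm:top}: a generator of $\KO_{4m}$ is realised by a spin manifold whose stable tangent bundle reduces to rank $6$ and which, with this reduction, is oriented bordant to a union of $\cp2$-bundles. In the psc cobordism category of \cite{ERW22}, the spin manifold produces a family of metrics on $D^6$, and the $\cp2$-bundles produce its nullhomotopy in a totally nonspin manifold. The use of projective bundles in this subject goes back to Stolz \cite{Sto92}; see also \cite{EW}.

\section{Preliminaries}
\subsection{Gluing and surgery}
We write $I=[0,1]$, $h_\circ$ for the round metric, $g_\tor$ for a torpedo metric on a disc with boundary value $h_\circ$, and $\cyl$ for a cylinder metric. A psc-metric $g$ on a cobordism $W\colon N_0\leadsto N_1$ with boundary values $h_0,h_1$ is \emph{right-stable} if the map $\R(V)_{h_1,h_2}\to\R(W\cup V)_{h_0,h_2}$, $G\mapsto g\cup G$, is a weak equivalence for all $V\colon N_1\leadsto N_2$ and all $h_2$. We use the following results.
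\begin{enumerate}[label=(F\arabic*)]
\item\label{F1} The map $\res$ is a Serre fibration \cite[Theorem 1.1]{EF21}.
\item\label{F2} Attaching a cylinder to the boundary is a weak equivalence. So is attaching a product bicollar to a manifold with right-angled corners \cite[\S2]{ERW19}. We often absorb attached cylinders into collars without comment.
\item\label{F3} Let $Z\times D^c\subset W$ be a tubular neighbourhood of a compact neat submanifold, with $c\ge3$. Let $g_Z$ be a flat metric on $Z$, cylindrical near $\partial Z$, and let $h\in\R(\partial W)$ equal $g_{\partial Z}+g_\tor$ near $\partial Z\times D^c$. Then the subspace of metrics equal to $g_Z+g_\tor$ near $Z\times D^c$ includes into $\R(W)_h$ by a weak equivalence. This is Chernysh's theorem, see \cite{EF21} and \cite[\S2.2]{ERW22}.
\item\label{F4} If $\dim W\ge6$ and $(W,N_1)$ is $2$-connected, then every $h_0\in\R(N_0)$ extends to a right-stable metric on $W$ \cite[\S1.2]{ERW19}.
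\item\label{F5} On a disc bundle of rank at least $3$ over a closed manifold, viewed as a cobordism from $\emptyset$, a psc connection metric with torpedo fibres is right-stable. This is due to Korda\ss, see \cite[\S3]{EW}.
\item\label{F6} Among spin manifolds, gluing a fixed psc-metric onto a family does not change its index difference. For a spin manifold $W$, the connecting map $\pi_{k+1}(\R(\partial W),h)\to\pi_k(\R(W)_h,g)$ preserves the index difference up to sign \cite[\S3]{BERW}.
\end{enumerate}

Statement \ref{F4} does not specify the outgoing boundary metric, and in one case we need to know it. We therefore repeat a version of the corner rounding argument from \cite{ERW19}.

\begin{lem}\label{lem:trace}
Let $Z$, $g_Z$ and $c$ be as in \ref{F3}. Let $(N',h')$ be a psc-manifold with boundary $C=\partial Z\times S^{c-1}$ and boundary metric $g_{\partial Z}+h_\circ$. Then the trace of the surgery
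\[N_0=N'\cup(\partial Z\times D^c)\ \leadsto\ N_1=N'\cup(Z\times S^{c-1})\]
has a right-stable metric with boundary values $h'\cup(g_{\partial Z}+g_\tor)$ and $h'\cup(g_Z+h_\circ)$, up to the insertion of cylindrical necks along $C$.
\end{lem}
\begin{proof}
Consider the flat L-shaped region $[0,3]^2\setminus(2,3]^2$. Join the midpoints $(3,1)$ and $(1,3)$ of its two ends by a smooth arc, straight and perpendicular near the ends. Change the metric in the interior so that it is a product near the arc. The arc cuts the region into a pentagon $P_1$ containing the origin and a pentagon $P_2$. Along the two edges meeting at $(2,2)$ attach a third pentagon $P_3$. Give it a metric which is flat near these edges and makes $P_2\cup P_3$ isometric to a flat rectangle near its boundary.

On $P_1\cup P_2$ and on $P_2\cup P_3$, the linear path to the flat metric is constant near the boundary. After scaling all the $P_i$ by one large constant, the scalar curvature along both paths is smaller in absolute value than that of $C$. Put $A=Z\times S^{c-1}$ and
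\[K_i=(N'\times J_i)\cup(C\times P_i)\cup(A\times J_i),\]
where the interval $J_i$ is glued to the two lateral sides of $P_i$. Each $K_i$ carries a psc-metric. Relative to the boundary, the metric on $K_2\cup K_3$ is isotopic to a cylinder and the metric on $K_1\cup K_2$ is isotopic to a product bicollar. For $V\colon N_1\leadsto N_2$ consider the gluing maps, with fixed boundary values,
\[\R(V)\to\R(K_3\cup V)\to\R(K_2\cup K_3\cup V)\to\R(K_1\cup K_2\cup K_3\cup V).\]
By \ref{F2}, both composites of two consecutive maps are weak equivalences. Hence all three maps are.

After lengthening the collars of $N'$ and $Z$, the incoming faces of $K_3$ are $N'$ and $A$, and they meet at a right angle. The trace is $W=(Z\times D^c)\cup_AK_3$, and we use $g_Z+g_\tor$ on the first piece. The map $\R(K_3\cup V)\to\R(W\cup V)$ is then the weak equivalence of \ref{F3}.
\end{proof}

For $n\ge6$ let $Q^n$ be the non-trivial linear $D^{n-2}$-bundle over $S^2$. The pair $(Q^n,\partial Q^n)$ is $2$-connected, and $\partial Q^n$ is simply connected and not spin. A connected, totally nonspin $n$-manifold contains an embedded $2$-sphere on which $w_2$ is non-zero, and hence contains $Q^n$. After an isotopy, $\inn Q^n$ contains any given disc in the interior.

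\subsection{The psc cobordism category}
For $G\in\{\Spin,\SO\}$ let $\T G(r)=\Sigma^r\mathrm{MT}G(r)$ be the Thom spectrum of $\mathbb{R}^r-U_r$, where $U_r\to BG(r)$ is the universal bundle. The group $\Omega_j^{G(r)}=\pi_j(\T G(r))$ consists of bordism classes of closed $j$-manifolds $X$ with a $G(r)$-vector bundle $V$ and a stable isomorphism $TX\cong V$. In particular, the $\alpha$-invariant is defined on $\Omega_j^{\Spin(r)}$.

Let $\cC_G$ be the topological category of closed $5$-manifolds and $6$-dimensional cobordisms $W\colon N_0\leadsto N_1$, all with $G$-structure, such that $(W,N_1)$ is $2$-connected. Let $\cP_G$ be the version in which objects carry psc-metrics and morphisms carry right-stable psc-metrics. In \cite{ERW22} these categories are called $\cC_\theta^2$ and $\cP_\theta^{2,\mathrm{rst}}$. Let $F_G\colon B\cP_G\to B\cC_G$ be the forgetful map and $\pi_*(F_G)$ its relative homotopy groups.

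A family of right-stable metrics on a fixed morphism $W$, with fixed boundary values, is a family of paths in $B\cP_G$ over a single path in $B\cC_G$. For $k\ge1$ and right-stable $g$ this defines a homomorphism
\[\tau\colon\pi_k(\R(W)_{h_0,h_1},g)\to\pi_{k+2}(F_G,(N_0,h_0)).\]
Composition of morphisms corresponds to concatenation of paths. Therefore gluing a fixed morphism of $\cP_G$ to either side of a family does not change its image under $\tau$, up to a change of base point.

\begin{thm}[Ebert--Randal-Williams]\label{thm:erw}
\begin{enumerate}
\item Disjoint union makes $F_G$ a map of special $\Gamma$-spaces. The Pontryagin--Thom map $B\cC_G\to\Omega^{\infty-1}\mathrm{MT}G(6)$, which takes disjoint unions to sums, is a weak equivalence. In particular $\pi_{k+2}(B\cC_G)\cong\Omega_{k+7}^{G(6)}$.
\item Let $(N,h)$ be an object such that $N\to BG(6)$ is $2$-connected. Then $\tau\colon\pi_k(\R(I\times N)_{h,h},\cyl)\to\pi_{k+2}(F_G,(N,h))$ is an isomorphism for $k\ge1$.
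\item If moreover $G=\Spin$, the following composition is $\pm\alpha$:
\[\Omega_{k+7}^{\Spin(6)}\to\pi_{k+2}(F_\Spin,(N,h))\xrightarrow{\tau^{-1}}\pi_k(\R(I\times N)_{h,h})\xrightarrow{\inddiff}\KO_{k+7}.\]
\end{enumerate}
\end{thm}
\noindent Part (i) is explained in \cite[\S1.2]{ERW22} and rests on \cite{GMTW,GRW}. Part (ii) combines \cite[Theorems C and D]{ERW22} with the delooping of the space of stable concordances stated in the same subsection. Part (iii) is the description of the delooped index difference in \cite[\S1.4 and \S8]{ERW22}, together with the index theorem of \cite{Ebe19}.

\subsection{Bundles of projective planes}
The ring $\pi_*^s(\cp\infty_+)$ is the bordism ring of stably framed manifolds $Y$ with a complex line bundle $L$. Let $\beta$ be the class of $\cp1$ with the bounding framing and the hyperplane bundle. For $a,b\in\Z$ define
\[E_{a,b}\colon\pi_{j-4}^s(\cp\infty_+)\to\Omega_j^{\SO(6)},\qquad[Y,L]\mapsto\bigl[\mathbb{P}(\C\oplus L^a\oplus L^{-b}),\,T_v\oplus\C\bigr],\]
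where $T_v$ is the vertical tangent bundle. The following theorem is purely topological, and we prove it in Section \ref{sec:ahat}.

\begin{thm}\label{thm:top}
For every $m\ge2$ there is an $x\in\Omega_{4m}^{\Spin(6)}$ such that $\alpha(x)$ generates $\KO_{4m}$ and the image of $x$ in $\Omega_{4m}^{\SO(6)}$ is an integral linear combination of the classes $E_{a,b}(\beta^{2m-2})$.
\end{thm}

\section{Proofs of the main results}
\noindent We first lift the classes $E_{a,b}(\beta^l)$ to $B\cP_\SO$. Since $\pi_0(B\cP_\SO)$ is a priori only a monoid, this requires the next lemma.

\begin{lem}\label{lem:invertible}
There is a $\mathrm{U}(2)$-invariant psc-metric $\gamma$ on $\cp2$ such that $(S^1\times\cp2,dt^2+\gamma)$ is invertible in $\pi_0(B\cP_\SO)$.
\end{lem}
\begin{proof}
For a Riemannian manifold $X$ with an isometric circle action, give $S^3\times_{S^1}X$ the connection metric for the Hopf connection over the round $2$-sphere of radius $r$. It is $\mathrm{U}(2)$-invariant, and by O'Neill's formulas its scalar curvature is $\mathrm{scal}_X+2r^{-2}-O(r^{-4})$. Fix a path of rotationally symmetric metrics of non-negative curvature on $S^2$, from $h_\circ$ to the double of a torpedo $D^2$. Choose $r$ so large that the connection metrics have psc along this path and for $X=(D^3,g_\tor)$.

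Let $g'$ be the resulting metric on $X'=S^3\times_{S^1}D^2=\cp2\setminus\inn D^4$. Its boundary is a Berger sphere with short fibres, which is joined to $h_\circ$ by a path of $\mathrm{U}(2)$-invariant psc-metrics. Running through this path slowly gives an invariant psc-metric $\kappa$ on a cylinder. Put $\gamma=g'\cup\kappa\cup g_\tor$.

Apply Lemma \ref{lem:trace} with $Z=S^1\times I$ and $c=4$. It gives a morphism of $\cP_\SO$ from a metric isotopic to $(S^1\times\cp2)\amalg(S^1\times\overline{\cp2})$ to the double of $S^1\times X'$. Up to a neck, the metric on the double is $dt^2+(g'\cup\kappa\cup\kappa^\op\cup g'^{\,\op})$. By shortening the path that defines $\kappa$, we deform it to $dt^2+(g'\cup g'^{\,\op})$. The path of metrics on $S^2$ deforms this to the boundary metric of $S^1\times(S^3\times_{S^1}D^3)$. By \ref{F5}, that boundary lies in the component of $\emptyset$.
\end{proof}

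\begin{lem}\label{lem:lift}
Let $j\ge8$ and $\xi\in\KO_j$. There is an $x\in\Omega_j^{\Spin(6)}$ with $\alpha(x)=\xi$ whose image in $\Omega_j^{\SO(6)}$ comes from $\pi_{j-5}(B\cP_\SO,\emptyset)$.
\end{lem}
\begin{proof}
The groups $\KO_{8i+1}$ and $\KO_{8i+2}$ equal $\eta\KO_{8i}$ and $\eta^2\KO_{8i}$, and lifts can be precomposed with $\eta$. By Theorem \ref{thm:top} it therefore suffices to lift $E_{a,b}(\beta^l)$ for $l\ge2$.

We have $\pi_2^s(\cp\infty_+)\cong H_2(\cp\infty)\oplus\pi_2^s$. So $\beta$ is also represented by a line bundle of degree one on $S^1\times S^1$, with the Lie framing on the first circle and the bounding framing on the second. Thus $\beta^l$ is represented by a line bundle $L$ on $S^1\times Y$, where $Y=S^1\times(S^2)^{l-1}$ has the product of the bounding framings.

View $\mathbb{P}(\C\oplus L^a\oplus L^{-b})$ as a bundle over $Y$ with fibre $S^1\times\cp2$. Choose a unitary connection on $L$ which is trivial over one circle $S^1\times\{y\}$. It gives each fibre a metric that is locally isometric to $dt^2+\gamma$, and globally so over $y$. We obtain a map $f$ from $Y$ to the space of objects of $\cP_\SO$. By Lemma \ref{lem:invertible}, $f$ lands in the union $P$ of the invertible components of $B\cP_\SO$, which is an infinite loop space by Theorem \ref{thm:erw} (i).

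Let $p_i\colon Y\to Y$ collapse the $i$-th sphere factor to its base point. The operator $\prod_i(1-p_i^*)$ projects the abelian group $[Y,P]$ onto the summand $\pi_{2l-1}(P)$ that belongs to the top cell, and it is natural for $H$-maps. The top-cell component of the Pontryagin--Thom map of a bundle over $Y$ is the bordism class of its total space. Hence the top-cell component of $f$ is a lift of $E_{a,b}(\beta^l)$.
\end{proof}

\begin{dfn}
A class $u\in\pi_k(\R(D^n)_{h_\circ},g_\tor)$ is \emph{evanescent} if the following holds. Let $M^n$ be compact, connected and totally nonspin, let $D^n\subset\inn M$ be an embedded disc, and let $g\in\R(M\setminus\inn D^n)_{h_\circ,h}$ for some $h\in\R(\partial M)$. Then $u\cup g$ is trivial in $\pi_k(\R(M)_h,g_\tor\cup g)$.
\end{dfn}

\begin{prop}\label{prop:six}
For $k\ge0$, every $\xi\in\KO_{k+7}$ is the index difference of an evanescent class on $D^6$.
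\end{prop}
\begin{proof}
Since $\KO_7=0$, we may assume $k\ge1$. Take $x\in\Omega_{k+7}^{\Spin(6)}$ from Lemma \ref{lem:lift}. By Theorem \ref{thm:erw} there is a $v\in\pi_k(\R(I\times S^5)_{h_\circ,h_\circ},\cyl)$ with index difference $\xi$ such that $\tau(v)$ is the image of $\pm x$ in $\pi_{k+2}(F_\Spin)$. Now forget the spin structures. The torpedo joins $\emptyset$ to $(S^5,h_\circ)$ in $B\cP_\SO$. So the choice of $x$ and the long exact sequence of $F_\SO$ give
\[\tau(v)=0\in\pi_{k+2}(F_\SO,(S^5,h_\circ)).\]

We claim that $u=g_\tor\cup v$ is evanescent. Given $M$ and $g$, choose $D^6\subset Q^6\subset M$ and put $W=Q^6\setminus\inn D^6\colon S^5\leadsto N=\partial Q^6$. By \ref{F4} there is a right-stable $g_W\in\R(W)_{h_\circ,h_1}$. By right-stability there is a $v'\in\pi_k(\R(I\times N)_{h_1,h_1},\cyl)$ with
\[v\cup g_W\cup\cyl=\cyl\cup g_W\cup v'.\]
Applying $\tau$ gives $\tau(v')=0$. As $N$ is simply connected and not spin, the map $N\to B\SO(6)$ is $2$-connected. Theorem \ref{thm:erw} (ii) now implies $v'=0$, so $v\cup g_W\cup\cyl$ is trivial. Again by right-stability, $g$ is isotopic relative to the boundary to a metric which extends $g_W\cup\cyl$. Hence $u\cup g$ is trivial.
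\end{proof}

Let $u\in\pi_k(\R(D^n)_{h_\circ},g_\tor)$ and let $h$ be a psc-metric on a compact $n$-manifold. By \ref{F3} there is a path, constant on the boundary, from $h$ to a metric which is a torpedo on some disc. Insert $u$ into this disc and transport the result back along the path. We call the resulting class $h\#u$; the choices will not matter. In the spin case it has the same index difference as $u$, by \ref{F6}.

\begin{prop}\label{prop:extend}
Let $u$ be an evanescent class on $D^n$ with $n\ge6$. Let $N^n$ be closed and connected and let $h\in\R(N)$. Let $M^{n+1}$ be compact, connected and totally nonspin, with $N$ as a boundary component, and let $g\in\R(M)$ restrict to $h$ on $N$. Then some class in $\pi_k(\R(M),g)$ restricts to $h\#u$ on $N$ and is constant on $\partial M\setminus N$.
\end{prop}
\begin{proof}
By \ref{F1} we can lift the path used to define $h\#u$. So we may assume that $h$ is a torpedo on a disc $D\subset N$. Embed $Q=Q^{n+1}$ in $\inn M$ and put $M'=M\setminus\inn Q$. By \ref{F4}, after an isotopy relative to $\partial M$ we have $g=q\cup g'$ with $q\in\R(Q)$ and $g'\in\R(M')$.

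Choose a tube $I\times D^n\subset M'$ from $D$ to a disc in $\partial Q$. Using \ref{F3}, deform the metric on $\partial Q$ to a metric $h_1$ that is a torpedo on this disc. Extend the deformation to $Q$ and $M'$ by \ref{F1}, keeping it constant on $\partial M$. Applying \ref{F3} once more, we may assume that $g'=dt^2+g_\tor$ on the tube.

Let $(u_y)_{y\in S^k}$ represent $u$. Define $g'_y$ to be $dt^2+u_y$ on the tube and $g'$ elsewhere. This family restricts to $h\#u$ on $N$ and to $h_1\#u$ on $\partial Q$. The latter is nullhomotopic, because $\partial Q$ is totally nonspin and $u$ is evanescent. By \ref{F1} it extends to a family $(q_y)$ in $\R(Q)$ based at $q$. Then $(q_y\cup g'_y)$ is the required family.
\end{proof}

\begin{prop}\label{prop:all}
For $n\ge6$ and $k\ge0$, every $\xi\in\KO_{n+k+1}$ is the index difference of an evanescent class on $D^n$.
\end{prop}
\begin{proof}
We use induction on $n$, starting with Proposition \ref{prop:six}. Let $\xi\in\KO_{n+k+2}$ be the index difference of an evanescent class $u$ of degree $k+1$ on $D^n$. Consider the class on $\partial(I\times S^n)$ which is $h_\circ\#u$ on $\{0\}\times S^n$ and constant on $\{1\}\times S^n$. Let $v\in\pi_k(\R(I\times S^n)_{h_\circ,h_\circ},\cyl)$ be its image under the connecting map of $\res$. By \ref{F6}, the class $g_\tor\cup v$ on $D^{n+1}$ has index difference $\pm\xi$.

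To see that it is evanescent, let $M^{n+1}$ and $g$ be as in the definition. The manifold $M^\circ=(I\times S^n)\cup(M\setminus\inn D^{n+1})$ is connected and totally nonspin. By naturality, $v\cup g$ is the image of $h_\circ\#u$ under the connecting map of $\res\colon\R(M^\circ)\to\R(\partial M^\circ)$. This image is trivial by Proposition \ref{prop:extend} and exactness.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B} and Corollary \ref{C}]
Let $u$ be an evanescent class with index difference $\xi$. The class $g_0\#u$ has the properties required in Theorem \ref{B}. In Corollary \ref{C}, the class $g\#u$ maps to $\xi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Let $\xi\in\KO_{d+k}$. Since $d-1\ge6$, Proposition \ref{prop:all} gives an evanescent class $u$ of degree $k$ on $D^{d-1}$ with index difference $\xi$. Insert it into one component of $\partial M$. The resulting class in $\pi_k(\R(\partial M),h)$ has index difference $\xi$, and it lifts to $\pi_k(\R(M),g)$ by Proposition \ref{prop:extend}.
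\end{proof}

\section{The $\ahat$-genus of bundles of projective planes}\label{sec:ahat}
\noindent It remains to prove Theorem \ref{thm:top}. Fix $m\ge2$ and put $l=2m-2$. For $a\in\Z$ and for a rational function $f(s)$ that is regular at $1$, let
\[t_a=\frac{1-s^a}{1+s^a},\qquad\Lambda(f)=\Bigl(\bigl(s\tfrac{d}{ds}\bigr)^lf\Bigr)(1).\]

\begin{lem}\label{lem:ahat}
If $a+b+c=0$, then
\[\ahat(E_{a,b}(\beta^l))=-2^{-l-3}\Lambda(t_at_b+t_bt_c+t_ct_a)\in\Z[\tfrac12].\]
In particular $\ahat(E_{1,0}(\beta^l))=-2^{1-2m}(2^{2m}-1)\frac{B_{2m}}{2m}$, where $B_{2m}$ is the Bernoulli number.
\end{lem}
\begin{proof}
Consider the projective bundle of a sum of three line bundles with Chern classes $x_1,x_2,x_3$. By the localisation formula, the fibre integral of $\ahat(T_v)$ is
\[\sum_i\prod_{j\ne i}\frac1{2\sinh\frac{x_j-x_i}2}=-\frac18\prod_{i<j}\frac1{\cosh\frac{x_i-x_j}4}.\]
Here we used that $\sum\sinh y_i=4\prod\sinh(y_i/2)$ if $y_1+y_2+y_3=0$. Under the same condition, $1/\prod\cosh y_i=1+\sum_{i<j}\tanh y_i\tanh y_j$. In our case the cyclic differences of the $x_i$ are $ax,bx,cx$ with $x=c_1(L)$. With $s=e^{x/2}$, the fibre integral is thus $-\frac18(1+t_at_b+t_bt_c+t_ct_a)$. The first formula follows from $\langle x^l,\beta^l\rangle=l!$. The second follows from $\tanh^2=1-\tanh'$ and the Taylor series of $\tanh$.
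\end{proof}

\subsection{Odd primes}
The numerator of $B_{2m}/2m$ can contain large primes, so the class $E_{1,0}(\beta^l)$ does not suffice.

\begin{prop}\label{prop:odd}
For every odd prime $p$ there are $a,b\in\Z$ such that $\ahat(E_{a,b}(\beta^l))$ is not divisible by $p$.
\end{prop}

We will show that otherwise certain Dedekind sums all vanish modulo $p$. The statement is close in spirit to Harder's theorem on denominators of Eisenstein classes, see \cite{BeSa}. The contradiction comes from the next lemma, a simple case of an argument of Washington \cite{Was78} and Sinnott \cite{Sin87}. Let $\K$ be an algebraic closure of $\mathbb{F}_p$.

\begin{lem}\label{lem:washington}
Let $f\in\mathbb{F}_p(z)$ have poles only at $\pm1$ and satisfy $f(1/z)=-f(z)$ and $f=z+O(z^2)$. Let $\zeta\in\K$ have order $2^n$. Let $\chi\colon(\Z/2^n)^\times\to\K^\times$ be a character with $\chi(-1)=-1$ that is injective on the residues congruent to $1$ modulo $4$. If $n$ is sufficiently large, depending only on $f$, then
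\[S_f(\chi)=\sum_{a\in(\Z/2^n)^\times}\chi(a)f(\zeta^a)\ne0.\]
\end{lem}
\begin{proof}
Let $q=p^2$ and let $2^e$ be the largest power of $2$ dividing $q-1$. The rational function $\Phi(z)=\sum_{\rho^{2^e}=1}\rho^{-1}f(\rho z)=2^ez+O(z^2)$ is non-zero. Take $n\ge2e$ so large that $\Phi$ vanishes at no root of unity of order $2^n$.

Suppose $S_f(\chi)=0$. We have $S_f(\chi)^q=\chi(q)^{-q}S_f(\chi^q)$, and the powers of $q$ modulo $2^n$ are all the residues $r\equiv1\ (2^e)$. Hence $S_f(\chi^r)=0$ for all these $r$. Put $\omega=\zeta^{2^{n-e}}$. Both $\omega$ and $\chi(1+2^{n-e})$ have order $2^e$, so $\chi(1+2^{n-e})=\omega^{-a_0}$ for some odd $a_0$.

In $\sum_r\chi(a_0)^{-r}S_f(\chi^r)$ only the terms with $\chi(a/a_0)^{2^e}=1$ survive. These are the terms with $a=\pm a_0(1+2^{n-e}b)$, and both signs contribute equally. Dividing by a power of $2$ gives
\[0=\sum_{b\in\Z/2^e}\omega^{-a_0b}f(\omega^{a_0b}\zeta^{a_0})=\Phi(\zeta^{a_0}),\]
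which contradicts the choice of $n$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:odd}]
We work in $\K(s)$ and put $P(a,b)=\Lambda(t_at_b)$. This is odd in each variable, since $t_{-a}=-t_a$. If the proposition fails, Lemma \ref{lem:ahat} gives
\begin{equation}\label{eq:three}
P(a,b)=P(a,a+b)+P(b,a+b)\qquad\text{for all }a,b\in\Z.
\end{equation}

\emph{Step 1: reciprocity.} Let $a$ and $b$ have opposite parity. Then $1+s^a$ and $1+s^b$ have no common zero $\zeta\in\K^\times$, since otherwise $(-1)^b=\zeta^{ab}=(-1)^a$. Let $\delta(a,b)$ be the value of $\Lambda$ on the sum of the principal parts of $t_at_b$ at the zeros of $1+s^b$. The function $t_at_b$ is regular at $0$ and $\infty$, and $\Lambda(1)=0$. So the partial fraction decomposition gives
\[P(a,b)=\delta(a,b)+\delta(b,a).\]
The function $\delta$ is odd in each variable. It also satisfies $\delta(a+2b,b)=\delta(a,b)$, because
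\[(t_{a+2b}-t_a)\,t_b=\frac{2s^a(1-s^b)^2}{(1+s^a)(1+s^{a+2b})}\]
is regular at the zeros of $1+s^b$.

\emph{Step 2: a Euclidean algorithm.} For $a$ odd and $c$ even put $\Delta(a,c)=\delta(a,c)-\delta(a+c,c)$. Step 1 gives
\[\Delta(a,0)=0,\qquad\Delta(a+c,c)=\Delta(a,-c)=-\Delta(a,c).\]
Let $a,b$ be odd and $c=a+b$. Then $\delta(b,c)=-\delta(a-c,c)=-\delta(a+c,c)$, so \eqref{eq:three} becomes
\[\Delta(a,a+b)=P(a,b)-\delta(a+b,a)-\delta(a+b,b).\]
By Step 1, each term on the right changes sign when $b$ is replaced by $-b$. Hence $\Delta(a,a+b)=-\Delta(a,a-b)=\Delta(a,b-a)$, that is, $\Delta(a,c)=\Delta(a,c-2a)$.

If $c\ne0$, we can change $a$ by a multiple of $c$ so that $0<2|a|\le|c|$, and then decrease $|c|$ by $2|a|$. This changes $\Delta$ at most by a sign. By induction on $|c|$, the function $\Delta$ vanishes identically.

\emph{Step 3: non-vanishing.} Let $c=2^{n-1}$ with $n$ large, and let $\zeta\in\K$ have order $2^n$. The following sums run over $(\Z/2^n)^\times$. We have
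\[t_c=-1+\frac2c\sum_b\frac1{1-\zeta^bs},\qquad(t_a-t_{a+c})(\zeta^{-b})=\frac{4\zeta^{ab}}{1-\zeta^{2ab}}.\]
Therefore
\[\Delta(a,c)=\frac8c\sum_bf_1(\zeta^{ab})f_2(\zeta^b),\quad\text{where }f_1=\frac z{1-z^2},\quad f_2=\bigl(z\tfrac d{dz}\bigr)^l\frac1{1-z}.\]
Both $f_1$ and $f_2$ satisfy the hypotheses of Lemma \ref{lem:washington}, since $l$ is even and positive. For $\chi$ as in that lemma we get
\[\sum_a\chi(a)\Delta(a,c)=\frac8c\,S_{f_1}(\chi)\,S_{f_2}(\chi^{-1})\ne0.\]
This contradicts Step 2.
\end{proof}

\subsection{The prime $2$}
We now need a small multiple of $E_{1,0}(\beta^l)$ that comes from spin bordism. Let $\trf\colon\pi_i^s(\cp\infty_+)\to\pi_{i+1}^s(\rp\infty_+)$ be the transfer of the circle bundle $\rp\infty\to\cp\infty$. At odd primes, the circle transfer also underlies the estimates of \cite{BERW}, through \cite{MS00}.

\begin{lem}\label{lem:transfer}
There is an integer $c_m$ with $c_m\trf(\beta^{2m-1})=0$ which is an odd multiple of $4m$ if $m$ is even, and an odd multiple of $8m$ if $m$ is odd.
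\end{lem}
\begin{proof}
Put $i=4m-1$. Unitary matrices act $S^1$-equivariantly on spheres, and orthogonal matrices act $\Z/2$-equivariantly. Under the Becker--Schultz equivalences this defines homomorphisms
\[j_\C\colon\pi_i(\mathrm U)\to\pi_{i-1}^s(\cp\infty_+),\qquad j_{\mathbb R}\colon\pi_i(\mathrm O)\to\pi_i^s(\rp\infty_+).\]
We use the following facts from \cite{BS74,MMM86,Seg71}, ignoring signs.
\begin{enumerate}
\item We have $\trf\circ j_\C=j_{\mathbb R}\circ r$, where $r$ is realification.
\item For the reflection map $R\colon\Sigma(\cp\infty_+)\to\mathrm U$, the composition $j_\C\circ R_*$ is the stabilisation homomorphism.
\item The group $\pi_i^s(\rp\infty_+)$ is a summand of the finite equivariant stable stem $\pi_i^{\Z/2}$. Under this inclusion, $j_{\mathbb R}$ is the equivariant $J$-homomorphism for multiples of the sign representation.
\end{enumerate}
The top cell of $(S^2)^{2m-1}$ splits off after one suspension, by the iterated Hopf construction. Hence $\beta^{2m-1}$ comes from $\pi_i(\Sigma(\cp\infty_+))$. By (i) and (ii), $\trf(\beta^{2m-1})$ lies in the image of $j_{\mathbb R}\circ r$. For even $m$, the image of $r$ is $2\pi_i(\mathrm O)$. As $3^{2m}-1$ and $8m$ contain the same power of $2$, it suffices to show that $3^{2m}-1$ annihilates the image of $j_{\mathbb R}$ after localising at $2$.

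By Lin's theorem \cite{Lin80}, which is the Segal conjecture for $\Z/2$, the $2$-primary part of $\pi_i^{\Z/2}$ injects into $\lim_N\pi_s^{-i}(\rp N_+)$. The group $\pi_s^{-i}(\rp N_+)$ classifies stable spherical fibrations over $S^{4m}\wedge\rp N_+$. Let $\xi\in\pi_i(\mathrm O)=\widetilde{\KO}(S^{4m})$. By (iii), the class $j_{\mathbb R}(\xi)$ maps to the sphere bundle of $\xi\otimes\sigma$, where $\sigma$ is the tautological real line bundle. We have $(\psi^3-1)(\xi\otimes\sigma)=(3^{2m}-1)\,\xi\otimes\sigma$. By the Adams conjecture \cite{Qui71}, the sphere bundle of this class is annihilated by a power of $3$.
\end{proof}

\begin{prop}\label{prop:two}
The class $2^{2m-1}c_mE_{1,0}(\beta^l)$ comes from an element of $\Omega_{4m}^{\Spin(6)}$ whose $\alpha$-invariant is an odd multiple of a generator.
\end{prop}
\begin{proof}
Passing to the zero set of a section of the rank $2$ bundle gives the maps $e$ and $e'$ in the Gysin cofibre sequences of spectra
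\begin{gather*}
S^0\to\T\SO(2)\xrightarrow{\ e\ }\Sigma^2\cp\infty_+,\\
\T\Spin(2)\xrightarrow{\ e'\ }\Sigma^2\cp\infty_+\xrightarrow{\ \trf\ }\Sigma\rp\infty_+.
\end{gather*}
By Lemma \ref{lem:transfer} there is a $y\in\Omega_{4m}^{\Spin(2)}$ with $e'(y)=c_m\beta^{2m-1}$. The map $B\Spin(2)\to B\SO(2)$ is the squaring map of $\cp\infty$, which is multiplicative and sends $\beta$ to $2\beta$. So the image $\bar y\in\Omega_{4m}^{\SO(2)}$ of $y$ satisfies
\[e(\bar y)=\beta z,\qquad\text{where }z=2^{2m-1}c_m\beta^l.\]

Write $z=[Y,L]$, let $E=\mathbb{P}(\C^2\oplus L)$, and let $H\to E$ be the hyperplane bundle. Then $T_v\oplus\C\cong(H\oplus H)\oplus(H\otimes L)$, and $H\oplus H$ has a canonical spin structure. This lifts $E_{1,0}(z)$ to a class
\[w\in\pi_{4m}\bigl(\T\Spin(4)\wedge\T\SO(2)\bigr).\]
The projection $\C^2\oplus L\to L$ defines a section of $H\otimes L$ with transverse zero set $\cp1\times Y$. Hence $(1\wedge e)(w)$ is the product of $z$ with the class
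\[[\cp1,H\oplus H,H]\in\pi_2(\T\Spin(4)\wedge\cp\infty_+)\cong\Omega_2^\Spin(\cp\infty).\]
This class is $1\wedge\beta$, because $S^2$ has only one spin structure. So $w-1\wedge\bar y$ lies in the kernel of $1\wedge e$, and therefore comes from $\pi_{4m}(\T\Spin(4))$. It follows that $w$ comes from $\T\Spin(4)\wedge\T\Spin(2)$, and so $E_{1,0}(z)$ comes from some $x\in\Omega_{4m}^{\Spin(6)}$.

By Lemma \ref{lem:ahat}, $\ahat(x)=-c_m(2^{2m}-1)B_{2m}/2m$. By the von Staudt--Clausen theorem, $B_{2m}$ has $2$-adic valuation $-1$. Thus $\ahat(x)$ is odd for even $m$ and twice an odd number for odd $m$. Under $\KO_{4m}\cong\Z$, the $\alpha$-invariant is $\ahat$ in the first case and $\ahat/2$ in the second.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:top}]
Consider the classes in $\Omega_{4m}^{\Spin(6)}$ whose oriented image is an integral combination of the $E_{a,b}(\beta^l)$. Their $\alpha$-invariants form a subgroup $\mathfrak a$ of $\KO_{4m}\cong\Z$. By Proposition \ref{prop:two}, $\mathfrak a$ contains an odd number. The map $\T\Spin(6)\to\T\SO(6)$ is an isomorphism on $\Z[\frac12]$-homology, so for all $a,b$ some multiple of $E_{a,b}(\beta^l)$ by a power of $2$ comes from $\Omega_{4m}^{\Spin(6)}$. By Proposition \ref{prop:odd}, $\mathfrak a$ is therefore not contained in $p\Z$ for any odd prime $p$. Hence $\mathfrak a=\Z$.
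\end{proof}

\end{document}
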